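\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{claim}[thm]{Claim}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\base}{base}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\hl}{\hat{\ell}}

\numberwithin{equation}{section}

\begin{document}

\title[Weil-Petersson convex hulls and short curves]{Convex hulls in the Weil-Petersson metric and short curves along Weil-Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}


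\begin{abstract}
We show that the Weil-Petersson (WP) convex hull of an arbitrary set projects, in the curve complex of every non-annular subsurface, to within uniformly bounded distance of the hull of the projection of the set. Consequently every hierarchically quasiconvex set is a bounded distance from a convex set, and every WP geodesic is a hierarchy path. We also show that a curve can become short in a convex hull, and in particular along a geodesic, only if it bounds a subsurface filled by subsurfaces with large coefficients.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Weil-Petersson (WP) metric gives the Teichm\"uller space $\Teich(S)$ two geometries. On the one hand its completion is a $\CAT(0)$ space, so it has geodesics, convex sets and convex hulls. On the other hand it is quasi-isometric to the pants graph \cite{br}, so it has subsurface projections, hierarchy paths and hierarchical hulls \cite{mm2,bkmm}. A quasi-isometry need not respect geodesics, let alone convexity, and it is a basic problem to decide how far the second geometry controls the first.
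\medskip

Brock, Masur and Minsky \cite{bmm1} proposed that the itinerary of a WP geodesic can be read from the subsurface coefficients of its end invariant. They confirmed this for geodesics with bounded combinatorics \cite{bmm2}. Modami treated the larger class of geodesics with narrow end invariant \cite{wpbehavior}, and used this control to prove an ending lamination theorem and a divergence criterion when the annular coefficients are bounded \cite{wpasymp}. These results rest on the stability of quasi-geodesics in the pants graph, which fails in the presence of large flats; a relative version holds in complexity three \cite{bm}. For comparison, Teichm\"uller geodesics do not backtrack in any curve complex \cite{rafi}, while word geodesics in the mapping class group can \cite{rv}.

Convex hulls are harder to control than geodesics. A hull is obtained by adding geodesics infinitely many times, so even bounded errors may accumulate. In a Hadamard manifold of pinched negative curvature the convex hull of a quasiconvex set stays near the set \cite{anderson,bowditch}, but this fails without a lower curvature bound \cite{ancona}. The WP curvatures are bounded away from neither $0$ nor $-\infty$.
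\medskip

In this paper we show that subsurface projections control all WP convex hulls, with no hypothesis on the combinatorics. For a set $A$ in the completion $\overline{\Teich(S)}$, let $\conv(A)$ be the smallest convex set containing $A$. For a subsurface $W$, let $\hull_W(A)$ be the union of the geodesics of the curve complex $\mathcal C(W)$ which join points of $\pi_W(A)$.

\begin{thm}\label{thm:hull}\textnormal{(Convex hull theorem)}
\begin{enumerate}[(1)]
\item There is a $D>0$, depending only on the topological type of $S$, with the following property. For every nonempty $A\subseteq\overline{\Teich(S)}$ and every non-annular essential subsurface $W\subseteq S$, the Hausdorff distance between $\pi_W(\conv(A))$ and $\hull_W(A)$ is at most $D$.
\item Given $\eta>0$ there is a $D(\eta)$ with the following property. If $A\subseteq\Teich(S)$, $x\in\conv(A)$ and $\alpha$ is a curve with $\ell_\alpha(x)\geq\eta$, then the annular projection $\pi_\alpha(x)$ is within $D(\eta)$ of $\hull_\alpha(A)$.
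\end{enumerate}
\end{thm}

In other words, the convex hull of a set lies in its hierarchical hull. The constants do not depend on the cardinality or the diameter of $A$. There is no reverse inclusion: a diagonal segment in a flat is convex, and its hierarchical hull is a rectangle.

Following \cite{bhs}, a set $A$ is \emph{$k$-hierarchically quasiconvex}, for a function $k:[0,\infty)\to[0,\infty)$, if two conditions hold. First, $\pi_W(A)$ is $k(0)$-quasiconvex for all non-annular $W$. Second, a point whose non-annular projections are all within $t$ of those of $A$ is within $k(t)$ of $A$.

\begin{cor}\label{cor:hqc}\textnormal{(Quasiconvex sets are nearly convex)}
A $k$-hierarchically quasiconvex subset of $\overline{\Teich(S)}$ is at bounded Hausdorff distance from its WP convex hull. The bound depends only on $k$ and $S$.
\end{cor}

The case of two points in Theorem \ref{thm:hull} gives the following.

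\begin{cor}\label{cor:path}\textnormal{(No backtracking)}
Every WP geodesic projects to an unparametrized quasi-geodesic in the curve complex of every non-annular essential subsurface, with constants depending only on $S$.
\end{cor}

Thus WP geodesics are hierarchy paths in the sense of \cite{bhs}.
\medskip

Our second theorem restricts the strata that a convex hull can approach. The Short Curve Conjecture (\cite[Conjecture 1.8]{bmm1}, in the form given in \cite[Conjecture 1.3]{wpbehavior}) predicted that a curve which is short along a WP geodesic bounds a subsurface with large coefficient. Minsky and Modami \cite{bottle} showed that this is false. The short curve in their examples bounds a subsurface which is only \emph{filled} by subsurfaces with large coefficients. We prove that there is no other way for a curve to become short; the formulation is suggested by their work.

\begin{thm}\label{thm:short}\textnormal{(Short curve theorem)}
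Given $R,\eta>0$ there is an $\epsilon>0$ with the following property. Let $A\subseteq\Teich(S)$ and let $\alpha$ be a curve with $\ell_\alpha\geq\eta$ on $A$. Suppose that $\ell_\alpha(x)<\epsilon$ for some $x\in\conv(A)$. Then $\alpha$ is a boundary curve of the subsurface filled by the essential subsurfaces $W$ which are disjoint from $\alpha$ and satisfy $\diam_W(A)>R$.
\end{thm}

Here annuli are allowed, and the annulus with core $\alpha$ counts as disjoint from $\alpha$. For $A=\{x,y\}$ the theorem is a statement about the geodesic $[x,y]$ and the coefficients $d_W(x,y)$. We do not claim a converse.

The two theorems extend the implication ``bounded combinatorics implies bounded geometry'' of \cite{bmm2} from geodesics to convex hulls. Farb and Mosher \cite[\S1.1]{fm} left open whether a convex cocompact subgroup of $\Mod(S)$ acts cocompactly on a convex set for the Teichm\"uller metric. We obtain the WP version of this statement.

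\begin{cor}\label{cor:core}\textnormal{(Convex cores)}
Given $R,\eta>0$ there is an $\epsilon>0$ such that, if $A$ lies in the $\eta$-thick part of $\Teich(S)$ and $\diam_W(A)\leq R$ for all $W\subsetneq S$, then $\conv(A)$ lies in the $\epsilon$-thick part. A convex cocompact subgroup of $\Mod(S)$ acts cocompactly on a nonempty closed WP convex subset of $\Teich(S)$.
\end{cor}

The proofs use neither curvature estimates nor stability of quasi-geodesics. The starting point is a consequence of the estimates of Wolpert \cite{wolb} and Wolf \cite{wolf} for the Hessian of length. If $\gamma$ has bounded length, then the \emph{difference}
$$\ell_\omega-\kappa\, i(\gamma,\omega)\,\ell_\gamma$$
is convex for a definite $\kappa>0$ and every curve $\omega$ (Lemma \ref{lem:hess}). By a maximum principle one can then move inside a convex hull, keeping $\gamma$ of bounded length, so that $\omega$ becomes longer by a definite amount.

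To prevent this growth from being absorbed by the collars of short curves, we replace $\ell_\omega$ by its infimum over a small WP ball. This function is still convex, and each move multiplies it by a definite factor (\S\ref{sec:motion}). If the hull strays far from $\hull_W(A)$, there is room for many moves. The resulting exponential growth contradicts the choice of an extremal point (\S\ref{sec:comb}). Theorem \ref{thm:short} is proved in \S\ref{sec:short}.

\section{Background}

\begin{notation}
The surface $S$ is orientable, of finite type, and has complexity $\xi=3g-3+b\geq2$. All constants may depend on the topological type of $S$. A quantity is \emph{uniformly bounded} if its bound depends on nothing else. The letter $C$ denotes a constant which may change from line to line.
\end{notation}

\subsection{Curve complexes and subsurface coefficients}
We refer to \cite{mm1,mm2} for curve complexes, markings and subsurface projections. A \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves. Two curves \emph{cross} if their intersection number is positive. A \emph{domain} is a connected essential subsurface other than a three-holed sphere; annuli and $S$ itself are included. The complexes $\mathcal C(W)$ are uniformly Gromov hyperbolic.

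A curve \emph{meets} the domain $W$ if its projection $\pi_W$ is nonempty, and is \emph{disjoint from} $W$ otherwise. We write $d_W(\cdot,\cdot)$ for the diameter of the union of two projections. For the annulus with core $\alpha$ we write $\pi_\alpha$ and $d_\alpha$, and we regard $\alpha$ as the boundary of this annulus. Markings are complete and clean, and $i(\gamma,\mu)$ is the total intersection number of $\gamma$ with the curves of a marking $\mu$. The Dehn twist about $\alpha$ is denoted by $T_\alpha$.

\begin{prop}\label{prop:comb}
There is a uniform constant $B$ such that the following hold.
\begin{enumerate}[(1)]
\item\label{c:int} The coefficients $d_W(\gamma,\omega)$ are bounded in terms of $i(\gamma,\omega)$. Conversely, if $d_W(\gamma,\omega)\leq R$ for every domain $W$ met by both curves, then $i(\gamma,\omega)$ is bounded in terms of $R$.
\item\label{c:bgi} Suppose that $\partial W$ meets $Y$, and that $d_W(\mu,\mu')>B$ for two markings $\mu,\mu'$. Then $\pi_Y(\partial W)$ is within $B$ of any geodesic from $\pi_Y(\mu)$ to $\pi_Y(\mu')$.
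\item\label{c:twist} If $\gamma$ and $\omega$ cross $\alpha$, then
\begin{align*}
i(\gamma,\omega)&\geq i(\omega,\alpha)\,\big(d_\alpha(\gamma,\omega)-B\big),\\
|i(T_\alpha^k\gamma,\omega)-i(\gamma,\omega)|&\leq|k|\,i(\gamma,\alpha)\,i(\omega,\alpha).
\end{align*}
Moreover $d_\alpha(T^k_\alpha\gamma,\omega)\leq B$ for some $k$ with $|k|\leq d_\alpha(\gamma,\omega)+B$.
\item\label{c:prod} For any marking $\mu$ we have $i(\gamma,\omega)\leq B\,i(\gamma,\mu)\,i(\omega,\mu)$.
\item\label{c:lim} Suppose that $M_n\to\infty$ and that $\gamma_n/M_n$ converges to a nonzero measured lamination $\nu$. Let $Y$ be the domain filled by a minimal component of $\nu$; it is an annulus if the component is a closed leaf. Then $\gamma_n$ meets $Y$ for large $n$, and $d_Y(\gamma_n,\mu)\to\infty$ for any fixed marking $\mu$.
\item\label{c:mark} Given a multi-curve $\sigma$ and a marking $\mu$, there is a marking $m$ with $\sigma\subseteq\base(m)$ and $d_W(m,\mu)\leq B$ for all domains $W$ disjoint from $\sigma$.
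\end{enumerate}
\end{prop}

For (\ref{c:int}) see \cite[Corollary D]{cr} and \cite{wat}. Part (\ref{c:bgi}) is the Bounded Geodesic Image Theorem \cite{mm2} when $W\subsetneq Y$, and Behrstock's inequality \cite{beh} when $W$ and $Y$ overlap. The first inequality of (\ref{c:twist}) is obtained by counting intersections in the collar of $\alpha$, in a metric where $\alpha$ is very short; for the rest see \cite{flp,mm2}. Part (\ref{c:prod}) follows by comparing intersection numbers with lengths on a thick surface where $\mu$ is short. Part (\ref{c:lim}) holds because every Hausdorff limit of the $\gamma_n$ contains the component; see \cite{kla} and \cite[\S4.3]{mm1}. For (\ref{c:mark}) see \cite[\S3]{bkmm}.

\subsection{Lengths and twisting}
By the Collar Lemma \cite[\S4.1]{buser}, a curve of length at most $L$ has an embedded collar of total width $w(L)\in(0,1]$. Hence
\begin{equation}\label{eq:collar}
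\ell_\gamma(x)\leq L\quad\Longrightarrow\quad\ell_\omega(x)\geq w(L)\,i(\gamma,\omega).
\end{equation}
Each $x\in\Teich(S)$ has a \emph{Bers pants decomposition} $P(x)$. It contains all curves of length at most $1$, and its curves have length at most a uniform constant $L_S\geq1$ \cite[\S5]{buser}. Adding shortest transversals gives a \emph{Bers marking} $\mu(x)$, and we set $\pi_W(x)=\pi_W(\mu(x))$.

There is a non-increasing function $L(\eta)\geq L_S$ such that the transversal of $\alpha\in P(x)$ has length at most $L(\eta)$ whenever $\ell_\alpha(x)\geq\eta$. It follows from this and (\ref{eq:collar}) that
\begin{equation}\label{eq:pin}
\ell_\gamma(x)\leq L\ \text{ and $\gamma$ meets $W$}\quad\Longrightarrow\quad d_W(\gamma,x)\leq C(L).
\end{equation}

We use the following estimate of Choi, Rafi and Series \cite[Lemma 7.2]{crs}. Let $P$ be a pants decomposition and $\omega\notin P$ a curve. Suppose that every pair of pants entered by $\omega$ has boundary lengths at most $L$ at $x$. Then
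\begin{equation}\label{eq:length}
\Big|\ell_\omega(x)-\sum_{\beta\in P}i(\omega,\beta)\Big(2\log^+\frac1{\ell_\beta(x)}+\ell_\beta(x)\,d_\beta(\omega,x)\Big)\Big|\leq C(L)\,i(\omega,P),
\end{equation}
where the sum is over the curves $\beta$ crossed by $\omega$. Up to a bounded error, $d_\beta(\omega,x)$ is the absolute value of the twisting number of $\omega$ about $\beta$ at $x$. When the Fenchel-Nielsen coordinates of $P$ are changed, this twisting number changes by the change in the twist parameter of $\beta$, measured in full turns, up to a uniformly bounded error \cite[Lemma 3.5]{minsky}.

\subsection{Weil-Petersson metric}
We write $d$ for the WP distance. The space $\Teich(S)$ is geodesically convex, and its completion is $\CAT(0)$. The topology of the completion is described by extended Fenchel-Nielsen coordinates, in which a length may vanish and the corresponding twist parameter is then forgotten; see \cite{wols} and \cite[\S2]{bmm1}. For non-annular $W$ the projection $\pi_W$ extends to the completion, by including the pinched curves in $P(x)$, and it is uniformly coarsely Lipschitz \cite{br,mm2}.

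Length-functions are convex, and the total length of a filling system of curves is proper \cite{woln}. Therefore the convex hull of a finite subset of $\Teich(S)$ has compact closure in $\Teich(S)$.

Represent a tangent vector $v$ at $x$ by a harmonic Beltrami differential, and let $|v|$ be its pointwise norm, lifted to the universal cover $\mathbb H^2$. The function
$$\mathcal E_v(p)=\int_{\mathbb H^2}e^{-2d_{\mathbb H^2}(p,q)}\,|v|^2(q)\,dA(q)$$
descends to the surface $x$.

\begin{thm}\label{thm:wolpert}\textnormal{(Wolpert)}
There is a universal constant $c_0$ such that for every closed geodesic $\gamma$, simple or not,
$$c_0^{-1}\int_\gamma\mathcal E_v\,ds\leq\Hess\ell_\gamma(v,v)\leq c_0\int_\gamma\mathcal E_v\,ds.$$
Moreover, the WP gradient of $\ell_\gamma$ is bounded in terms of an upper bound for $\ell_\gamma$.
\end{thm}

In \cite[\S3]{wolb} the Hessian is compared with the integral of $|v|^2e^{-2\dist(\cdot,\gamma)}$ over the annular cover of $\gamma$. This gives the form above, since $\int_{\tilde\gamma}e^{-2d_{\mathbb H^2}(p,q)}\,ds(p)$ is comparable to $e^{-2\dist(q,\tilde\gamma)}$ for a lift $\tilde\gamma$. The estimate can also be read from Wolf's formula for the Hessian \cite{wolf}. For the gradient see \cite[Lemma 3.12]{wolb} when $\gamma$ is simple. A primitive non-simple geodesic of bounded length stays in a thick part of the surface, where $|v|$ is bounded by a multiple of the WP norm of $v$, and the bound follows from the first variation formula.

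\subsection{Gates}
The sets $\hull_W(A)$ are uniformly quasiconvex. So nearest point projection to $\hull_W(A)$ is coarsely well defined and coarsely Lipschitz. These projections can be realized simultaneously by a marking.

\begin{thm}\label{thm:gate}\textnormal{(\cite[\S5]{bkmm}, \cite[Lemmas 5.5 and 6.2]{bhs})}
For every nonempty $A\subseteq\Teich(S)$ and $x\in\Teich(S)$ there is a marking $G_A(x)$, depending only on $A$ and $\mu(x)$, with the following property. For every domain $W$, the set $\pi_W(G_A(x))$ is uniformly close to a nearest point of $\hull_W(A)$ to $\pi_W(x)$.
\end{thm}

We call $G_A(x)$ the \emph{gate} of $x$. The constant in the theorem does not depend on $A$.

\section{Convex functions}

\subsection{Differences of length-functions}

\begin{lem}\label{lem:hess}
Given $L$ there is a $\kappa(L)>0$ with the following properties. Let $\gamma$ and $\omega$ be closed geodesics on $x$, with $\ell_\gamma(x)\leq L$.
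\begin{enumerate}[(1)]
\item If $\gamma$ and $\omega$ are simple, then $\Hess\ell_\omega\geq\kappa(L)\,i(\gamma,\omega)\Hess\ell_\gamma$ at $x$.
\item If $\gamma$ and $\omega$ have a common point and $\ell_\omega(x)\geq1$, then $\Hess\ell_\omega\geq\kappa(L)\Hess\ell_\gamma$ at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $v$ and let $E$ be the maximum of $\mathcal E_v$ on $\gamma$. By Theorem \ref{thm:wolpert}, $\Hess\ell_\gamma(v,v)\leq c_0LE$. The triangle inequality gives
$$\mathcal E_v(p)\leq e^{2d_{\mathbb H^2}(p,p')}\mathcal E_v(p').$$
So $\mathcal E_v\geq e^{-2(L+1)}E$ on the $1$-neighborhood of $\gamma$. In case (1), $\omega$ crosses the collar of $\gamma$ in $i(\gamma,\omega)$ disjoint arcs, and so spends length at least $w(L)\,i(\gamma,\omega)$ in this neighborhood. In case (2) it spends length at least $1$ there. Now apply the lower bound of Theorem \ref{thm:wolpert} to $\omega$.
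\end{proof}

\subsection{A maximum principle}
A \emph{length region} is a subset $\Omega\subseteq\Teich(S)$ defined by finitely many inequalities $F_j\leq c_j$, where each $F_j$ is a sum of length-functions. It is closed and convex. Let $\partial\Omega$ be the set of points of $\Omega$ where at least one of the inequalities is an equality.

\begin{lem}\label{lem:max}
Let $A\subseteq\Teich(S)$, let $\Omega$ be a length region, and let $u:\Omega\to\mathbb R$ be convex. For any $x\in\conv(A)\cap\Omega$ and $t>0$ there is an $x'\in\conv(A)\cap\Omega$ such that $u(x')>u(x)-t$, and either $x'\in\partial\Omega$ or $x'\in A$.
\end{lem}

\begin{proof}
Suppose not. Let $K$ be the set of $y\in\conv(A)$ such that either $y\notin\Omega$ or $u(y)\leq u(x)-t$. Then $K$ contains $A$ and $\conv(A)\cap\partial\Omega$.

A geodesic between two points of $K$ lies in $\conv(A)$, and meets $\Omega$ in a closed interval, possibly empty. Each end point of this interval is an end point of the geodesic or lies in $\partial\Omega$. So $u\leq u(x)-t$ at both end points, and hence on the whole interval. Thus $K$ is convex, and $K=\conv(A)$. This is absurd since $x\notin K$.
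\end{proof}

\subsection{Truncated length-functions}
Given $r>0$ and a function $F$ on $\Teich(S)$, define its \emph{truncation} by
$$\hat F(x)=\inf\{F(y):y\in\Teich(S),\ d(x,y)\leq r\}.$$
Truncation is a form of infimal convolution, so it preserves convexity. We need the following local version. Let $\gamma$ be a closed geodesic or a union of two. Say that $r$ is \emph{small for $(\gamma,L)$} if
$$\ell_\gamma(x)\leq L+2\ \text{ and }\ d(x,y)\leq r\quad\Longrightarrow\quad|\ell_\gamma(x)-\ell_\gamma(y)|\leq\tfrac12.$$
By the gradient bound in Theorem \ref{thm:wolpert}, given $L$ there is an $r$ which is small for $(\gamma,L)$ for all $\gamma$.

\begin{lem}\label{lem:trunc}
Suppose that $r$ is small for $(\gamma,L)$, that $K>0$, and that $\ell_\omega-K\ell_\gamma$ is convex on $\{\ell_\gamma\leq L+3\}$. Let $u$ be the truncation of $\ell_\omega-K\ell_\gamma$. Then on $\{\ell_\gamma\leq L+2\}$ the function $u$ is convex and satisfies
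$$|u-(\hl_\omega-K\ell_\gamma)|\leq K/2.$$
\end{lem}

\begin{proof}
The inequality follows from the smallness of $r$. Let $x_t$, $t\in[0,1]$, be a geodesic in $\{\ell_\gamma\leq L+2\}$. Choose $y_0$ and $y_1$ within $r$ of $x_0$ and $x_1$. The geodesic $y_t$ joining them lies in $\{\ell_\gamma\leq L+3\}$, and $d(x_t,y_t)\leq r$ by convexity of the $\CAT(0)$ distance. With $F=\ell_\omega-K\ell_\gamma$ we get
$$u(x_t)\leq F(y_t)\leq(1-t)F(y_0)+tF(y_1).$$
Now take the infimum over $y_0$ and $y_1$.
\end{proof}

The next lemma says that truncation ignores both the collars of very short curves and the twisting about them.

\begin{lem}\label{lem:upper}
Given $r>0$, every sufficiently small $\epsilon>0$ has the following property. For any $x\in\Teich(S)$ and any multi-curve $\sigma$ there is a $y$ with $d(x,y)\leq r$ such that the curves of $P(x)$ have length at most $L_S$ at $y$, and every $\omega\in\sigma\setminus P(x)$ satisfies
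$$\ell_\omega(y)\leq C(\epsilon)\,i(\omega,P(x))+\sum_{\beta\in P(x),\ \ell_\beta(x)\geq\epsilon}\ell_\beta(x)\,i(\omega,\beta)\,d_\beta(\omega,x).$$
\end{lem}

\begin{proof}
Use Fenchel-Nielsen coordinates for $P(x)$, and let $\tau$ be the set of curves with $\ell_\beta(x)<\epsilon$. Define $y$ by changing only the coordinates of the curves $\beta\in\tau$. Set $\ell_\beta(y)=\epsilon$. If $\sigma$ crosses $\beta$, choose the twist parameter so that $d_\beta(\sigma,y)$ is uniformly bounded. The inequality then follows from (\ref{eq:length}) and the remarks after it.

Pinching $\tau$ in either $x$ or $y$ gives the same point $z\in\overline{\Teich(S)}$. Up to the action of $\Mod(S)$, points with a Bers pants decomposition are covered by finitely many compact boxes of extended Fenchel-Nielsen coordinates, with lengths in $[0,L_S]$ and twists in $[0,1]$. The coordinate maps from these boxes to $\overline{\Teich(S)}$ are uniformly continuous. Hence $d(x,z)$ and $d(y,z)$ tend to $0$ with $\epsilon$, uniformly in $x$ and $\sigma$.
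\end{proof}

\section{Motion inside a convex hull}\label{sec:motion}

Throughout this section $A$ is a nonempty subset of $\Teich(S)$. No constant depends on $A$.

\subsection{Opening a short curve}
We first show that a moderately short curve can be opened, within the hull, with only bounded twisting. Related comparisons of length and twisting along single geodesic segments are proved in \cite[\S4]{wpbehavior}.

\begin{lem}\label{lem:open}
Let $x\in\conv(A)$ and $0<\eta\leq\ell_\alpha(x)\leq1$. Then there is an $x'\in\conv(A)$ such that $\ell_\alpha(x')\leq1$, $d_\alpha(x,x')\leq C(\eta)$, and either $\ell_\alpha(x')=1$ or $x'\in A$.
\end{lem}

\begin{proof}
Let $L=L(\eta)$ and $\kappa=\kappa(L+1)$. The transversal $\gamma$ of $\alpha$ at $x$ has length at most $L$. By Lemma \ref{lem:hess}(1), the function $u=\ell_\alpha-\kappa\ell_\gamma$ is convex on
$$\Omega=\{\ell_\alpha\leq1,\ \ell_\gamma\leq L+1\}.$$
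Let $x'$ be given by Lemma \ref{lem:max} with $t=\kappa/2$. By (\ref{eq:pin}), $d_\alpha(x,x')\leq2C(L+1)$. If $x'\in A$ or $\ell_\alpha(x')=1$, we are done. Otherwise $\ell_\gamma(x')=L+1$, and so $\ell_\alpha(x')\geq\ell_\alpha(x)+\kappa/2$. In that case repeat the argument starting from $x'$. The process stops after at most $2/\kappa+1$ steps.
\end{proof}

\subsection{Growth of truncated length}
We fix the following constants, in this order, for the rest of this section and for \S\ref{sec:comb}:
$$w_0=w(L(1)+1),\qquad\epsilon_1=\frac{w_0}{8\xi},\qquad L_1=L(\epsilon_1),\qquad w_1=w(L_1+1).$$
Next choose $r$ which is small for $(\gamma,L_1)$ for all curves $\gamma$. Finally choose $\epsilon\leq w_1$ for which Lemma \ref{lem:upper} holds. For a curve $\omega$ define
$$I_\omega(x)=\max\{i(\gamma,\omega):\gamma\text{ is a curve with }\ell_\gamma(x)\leq L_1\}.$$
By (\ref{eq:collar}) and the choice of $r$,
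\begin{equation}\label{eq:lower}
\hl_\omega(x)\geq w_1I_\omega(x).
\end{equation}

We say that $\omega$ is a \emph{curve of} the domain $Y$ if either $Y$ is non-annular and $\omega$ is a vertex of $\mathcal C(Y)$, or $Y$ is the annulus with core $\omega$. In both cases every curve crossing $\omega$ meets $Y$.

\begin{lem}\label{lem:step}
There are uniform positive constants $c,\theta$ and $D_1$ with the following property. Let $\omega$ be a curve of $Y$. Let $x\in\conv(A)$ satisfy $\hl_\omega(x)\geq w_1$, and $d_Y(x,a)>D_1$ for all $a\in A$. Then there is an $x'\in\conv(A)$ with $d_Y(x,x')\leq D_1$,
$$\hl_\omega(x')\geq(1+c)\,\hl_\omega(x)\qquad\text{and}\qquad\max\{I_\omega(x),I_\omega(x')\}\geq\theta\,\hl_\omega(x).$$
\end{lem}

\begin{proof}
Write $\lambda=\hl_\omega(x)$. The constant $\theta\leq1/L_S$ is chosen in Case 3. In each case we produce a point $x'$ for which $d_Y(x,x')$ is uniformly bounded, and we take $D_1$ to be the largest of these bounds. The hypothesis then guarantees that $x'\notin A$.
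\medskip

\noindent{\bf Case 1:} $I_\omega(x)\geq\theta\lambda$.

Let $\gamma$ realize $I_\omega(x)$, and let $K=\kappa(L_1+3)\,i(\gamma,\omega)$. By Lemmas \ref{lem:hess}(1) and \ref{lem:trunc}, the truncation $u$ of $\ell_\omega-K\ell_\gamma$ is convex on $\Omega=\{\ell_\gamma\leq L_1+2\}$. Let $x'$ be given by Lemma \ref{lem:max} with $t=K/2$. Since $\gamma$ meets $Y$, (\ref{eq:pin}) bounds $d_Y(x,x')$. So $x'\notin A$, and therefore $\ell_\gamma(x')=L_1+2$. Using the inequality of Lemma \ref{lem:trunc} at $x'$ and at $x$ we get
$$\hl_\omega(x')\geq u(x')+K(L_1+\tfrac32)\geq u(x)+K(L_1+1)\geq\lambda+\tfrac K2.$$
Since $K\geq\kappa(L_1+3)\,\theta\lambda$, this is the required growth.
\medskip

\noindent{\bf Case 2:} $\ell_\omega(x)\leq\frac14$.

We have $\ell_\omega(x)\geq\lambda\geq w_1$. Let $x'$ be given by Lemma \ref{lem:open} with $\alpha=\omega$ and $\eta=w_1$. Then $d_Y(x,x')$ is uniformly bounded, by that lemma if $Y$ is an annulus and by (\ref{eq:pin}) otherwise. So $\ell_\omega(x')=1$. Hence $\hl_\omega(x')\geq\frac12\geq2\lambda$. The transversal of $\omega$ at $x'$ has length at most $L(1)\leq L_1$, so $I_\omega(x')\geq1\geq\lambda$.
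\medskip

\noindent{\bf Case 3:} $I_\omega(x)<\theta\lambda$ and $\ell_\omega(x)>\frac14$.

We first note that $\omega\notin P(x)$. Otherwise its transversal would have length at most $L_1$, giving $I_\omega(x)\geq1\geq\theta L_S\geq\theta\lambda$.

Every $\beta\in P(x)$ has $i(\omega,\beta)\leq I_\omega(x)$. If moreover $\ell_\beta(x)\geq\epsilon_1$, the transversal of $\beta$ has length at most $L_1$. Applying Proposition \ref{prop:comb}(\ref{c:twist}) to this transversal gives $i(\omega,\beta)\,d_\beta(\omega,x)\leq C\,I_\omega(x)$. Therefore Lemma \ref{lem:upper} yields a uniform $C_1$ with
$$\lambda\leq C_1I_\omega(x)+\epsilon_1\sum_{\beta\in P(x),\ \epsilon\leq\ell_\beta(x)<\epsilon_1}i(\omega,\beta)\,d_\beta(\omega,x).$$
Require $\theta\leq1/(2C_1)$. Then some $\alpha\in P(x)$ with $\epsilon\leq\ell_\alpha(x)<\epsilon_1$ crosses $\omega$ and satisfies
$$i(\omega,\alpha)\,d_\alpha(\omega,x)\geq\frac\lambda{2\xi\epsilon_1}.$$
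Let $x'$ be given by Lemma \ref{lem:open} for $\alpha$, with $\eta=\epsilon$. The curve $\alpha$ meets $Y$ and has length at most $1$ at both $x$ and $x'$, so $d_Y(x,x')$ is uniformly bounded. Hence $\ell_\alpha(x')=1$.

The transversal $\gamma$ of $\alpha$ at $x'$ has length at most $L(1)$, and $d_\alpha(\gamma,x)$ is uniformly bounded. By Proposition \ref{prop:comb}(\ref{c:twist}) there is a uniform $C_2$ with
$$i(\gamma,\omega)\geq i(\omega,\alpha)\big(d_\alpha(\omega,x)-C_2\big)\geq\frac\lambda{2\xi\epsilon_1}-C_2\theta\lambda.$$
Require also $\theta\leq1/(4\xi\epsilon_1C_2)$. Then $i(\gamma,\omega)\geq\lambda/(4\xi\epsilon_1)=2\lambda/w_0$. Thus $I_\omega(x')\geq\lambda$. Finally $\ell_\gamma\leq L(1)+1$ on the $r$-ball about $x'$, so (\ref{eq:collar}) gives $\hl_\omega(x')\geq w_0\,i(\gamma,\omega)\geq2\lambda$.
\end{proof}

\begin{prop}\label{prop:growth}
Given $\Lambda\geq1$ there is a $D_2(\Lambda)$ with the following property. Let $\omega$ be a curve of $Y$. Let $x\in\conv(A)$ satisfy $I_\omega(x)>0$, and $d_Y(x,a)>D_2(\Lambda)$ for all $a\in A$. Then there is an $x'\in\conv(A)$ with
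$$d_Y(x,x')\leq D_2(\Lambda)\qquad\text{and}\qquad I_\omega(x')\geq\Lambda\,I_\omega(x).$$
\end{prop}

\begin{proof}
Choose $k$ with $\theta(1+c)^kw_1\geq\Lambda$, and let $D_2(\Lambda)=(k+1)D_1$. By (\ref{eq:lower}), $\hl_\omega(x)\geq w_1I_\omega(x)\geq w_1$. So we may apply Lemma \ref{lem:step} $k+1$ times, obtaining points $x=x_0,x_1,\dots,x_{k+1}$. One of $x_k$ and $x_{k+1}$ has
$$I_\omega\geq\theta\,\hl_\omega(x_k)\geq\theta(1+c)^kw_1I_\omega(x).\qedhere$$
\end{proof}

\section{Combinatorial control}\label{sec:comb}

\subsection{Stability of gates}
The motion in Proposition \ref{prop:growth} is controlled only in $\mathcal C(Y)$. This is enough to control the gate in every domain that interacts with $Y$.

\begin{lem}\label{lem:gates}
There is a uniform $D_3$ with the following property. Suppose that
$$\dist(\pi_Y(x),\hull_Y(A))\geq d_Y(x,x')+D_3.$$
Then $d_W(G_A(x),G_A(x'))$ is uniformly bounded for every domain $W$ which equals $Y$, is contained in $Y$, contains $Y$ or overlaps $Y$.
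\end{lem}

An annulus about a boundary curve of a domain is regarded here as disjoint from that domain.

\begin{proof}
We show that the nearest point projections of $\pi_W(x)$ and $\pi_W(x')$ to $\hull_W(A)$ are uniformly close. For $W=Y$ this follows from hyperbolicity, since a geodesic from $\pi_Y(x)$ to $\pi_Y(x')$ stays far from $\hull_Y(A)$.

Suppose that $W$ is properly contained in $Y$ or overlaps $Y$, so that $\partial W$ meets $Y$. If both $\diam_W(A)>B$ and $d_W(x,x')>B$, then Proposition \ref{prop:comb}(\ref{c:bgi}) places $\pi_Y(\partial W)$ within $B$ of $\hull_Y(A)$, and also within $B$ of a geodesic from $\pi_Y(x)$ to $\pi_Y(x')$. For $D_3$ large this is impossible. So one of the two quantities is at most $B$, and in either case the nearest point projections are uniformly close.

Finally suppose that $Y$ is properly contained in $W$, and let $z\in\pi_W(\partial Y)$. For $D_3$ large we have $d_Y(x,a)>B$ for all $a\in A$. By Proposition \ref{prop:comb}(\ref{c:bgi}), with the roles of the domains exchanged, $z$ is uniformly close to every geodesic from $\pi_W(x)$ to a point of $\pi_W(A)$.

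Let $p$ be a nearest point of $\hull_W(A)$ to $\pi_W(x)$. It lies on a geodesic $[q,q']$ with $q,q'\in\pi_W(A)$. By hyperbolicity $z$ is uniformly close to $[\pi_W(x),p]\cup[p,q]$, and also to $[\pi_W(x),p]\cup[p,q']$. A point close to both $[p,q]$ and $[p,q']$ is close to $p$. So $z$ is uniformly close to $[\pi_W(x),p]$, and therefore $p$ is uniformly close to the nearest point projection of $z$. The same argument applies to $x'$.
\end{proof}

\subsection{The main estimate}

\begin{thm}\label{thm:main}
There is a uniform $M_0$ with the following property. Let $A\subset\Teich(S)$ be finite, let $x\in\conv(A)$, and let $\gamma$ be a curve with $\ell_\gamma(x)\leq L_1$. Then $i(\gamma,G_A(x))\leq M_0$.
\end{thm}

\begin{proof}
Let $M(A)$ be the supremum of $i(\gamma,G_A(x))$ over all such $x$ and $\gamma$. Since $\conv(A)$ has compact closure in $\Teich(S)$, only finitely many curves $\gamma$ and Bers markings $\mu(x)$ occur. So the supremum is finite and is attained.

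Suppose that there are finite sets $A_n$ with $M_n=M(A_n)\to\infty$, and let $M_n$ be attained at $x_n$ and $\gamma_n$. There are finitely many $\Mod(S)$-orbits of markings. So after passing to a subsequence and translating each $A_n$, together with its Bers markings and gates, we may assume that $G_{A_n}(x_n)=G$ is a fixed marking. Since $i(\gamma_n,G)=M_n$, we may also assume that $\gamma_n/M_n$ converges to a nonzero measured lamination $\nu$.

Let $Y$ be the domain filled by a minimal component of $\nu$. By Proposition \ref{prop:comb}(\ref{c:lim}), $d_Y(\gamma_n,G)\to\infty$. By (\ref{eq:pin}) and the defining property of the gate,
\begin{equation}\label{eq:far}
\dist(\pi_Y(x_n),\hull_Y(A_n))\to\infty.
\end{equation}
Fix a curve $\omega$ of $Y$. For large $n$ the curve $\gamma_n$ crosses $\omega$, so $I_\omega(x_n)\geq i(\gamma_n,\omega)>0$.

Now fix $\Lambda\geq1$. By (\ref{eq:far}), Proposition \ref{prop:growth} applies for all large $n$. It gives points $x'_n\in\conv(A_n)$ and curves $\gamma'_n$ such that
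\begin{equation}\label{eq:new}
\ell_{\gamma'_n}(x'_n)\leq L_1,\qquad d_Y(x_n,x'_n)\leq D_2(\Lambda),\qquad i(\gamma'_n,\omega)\geq\Lambda\,i(\gamma_n,\omega).
\end{equation}
Let $G'_n=G_{A_n}(x'_n)$. By the definition of $M_n$,
\begin{equation}\label{eq:extremal}
i(\gamma'_n,G'_n)\leq M_n.
\end{equation}
By (\ref{eq:far}), Lemma \ref{lem:gates} applies to $x_n$ and $x'_n$ for large $n$. The bound that it gives for $d_W(G,G'_n)$ does not depend on $\Lambda$. We get a contradiction in each of the two following cases.
\medskip

\noindent{\bf Case 1:} $Y$ is not an annulus.

Since $i(\nu,\omega)>0$, there is a $b>0$ with $i(\gamma_n,\omega)\geq bM_n$ for large $n$. Lemma \ref{lem:gates} covers every domain $W$ met by $\omega$. For these domains $d_W(\omega,G'_n)$ is therefore bounded in terms of $i(\omega,G)$. By Proposition \ref{prop:comb}(\ref{c:int}), applied to each curve of $G'_n$, we have $i(\omega,G'_n)\leq N$ for large $n$, with $N$ independent of $\Lambda$. Now Proposition \ref{prop:comb}(\ref{c:prod}), (\ref{eq:new}) and (\ref{eq:extremal}) give
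$$\Lambda bM_n\leq i(\gamma'_n,\omega)\leq B\,i(\gamma'_n,G'_n)\,i(\omega,G'_n)\leq BNM_n.$$
This is false when $\Lambda>BN/b$.
\medskip

\noindent{\bf Case 2:} $Y$ is the annulus with core $\omega$.

Let $t_n=d_\omega(\gamma_n,G)$, so that $t_n\to\infty$. We claim that there is a $b>0$ with
\begin{equation}\label{eq:heavy}
t_n\,i(\gamma_n,\omega)\geq bM_n\quad\text{for large }n.
\end{equation}
By Proposition \ref{prop:comb}(\ref{c:twist}) there are integers $k_n$, with $|k_n|\leq t_n+C$, such that $d_\omega(T^{k_n}_\omega\gamma_n,G)$ is bounded. Suppose that $t_n\,i(\gamma_n,\omega)/M_n\to0$ along a subsequence. By the second inequality of Proposition \ref{prop:comb}(\ref{c:twist}), $T^{k_n}_\omega\gamma_n/M_n$ also converges to $\nu$ along this subsequence. This contradicts Proposition \ref{prop:comb}(\ref{c:lim}), and (\ref{eq:heavy}) follows.

By (\ref{eq:pin}), (\ref{eq:new}) and Lemma \ref{lem:gates} we have $d_\omega(\gamma'_n,G'_n)\geq t_n-D_2(\Lambda)-C$. Apply the first inequality of Proposition \ref{prop:comb}(\ref{c:twist}) to $\gamma'_n$ and a curve of $G'_n$ that crosses $\omega$. For large $n$ we get
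$$M_n\geq i(\gamma'_n,G'_n)\geq\tfrac12t_n\,i(\gamma'_n,\omega)\geq\tfrac12\Lambda bM_n.$$
This is false when $\Lambda>2/b$.
\end{proof}

\subsection{The convex hull theorem}

\begin{proof}[Proof of Theorem \ref{thm:hull}]
First let $A\subseteq\Teich(S)$ and $x\in\conv(A)$. The set $\conv(A)$ is the union of the convex hulls of the finite subsets of $A$. So to bound the distance from $\pi_W(x)$ to $\hull_W(A)$ we may assume that $A$ is finite.

Suppose that $W$ is met by a curve $\gamma$ with $\ell_\gamma(x)\leq L_1$. By Theorem \ref{thm:main}, Proposition \ref{prop:comb}(\ref{c:int}) and (\ref{eq:pin}), $d_W(x,G_A(x))$ is uniformly bounded. So $\pi_W(x)$ is uniformly close to $\hull_W(A)$. This applies to every non-annular $W$, with $\gamma$ a curve of $P(x)$. It also applies to the annulus about any $\alpha$ with $\ell_\alpha(x)\geq1$, with $\gamma$ a curve of $P(x)$ or the transversal of $\alpha$.

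If $\eta\leq\ell_\alpha(x)<1$, let $x'$ be given by Lemma \ref{lem:open}. Either $x'\in A$ or $\ell_\alpha(x')=1$, so $\pi_\alpha(x')$ is uniformly close to $\hull_\alpha(A)$. Since $d_\alpha(x,x')\leq C(\eta)$, part (2) follows.

Now let $A\subseteq\overline{\Teich(S)}$ and let $W$ be non-annular. Choose $A'\subseteq\Teich(S)$ at Hausdorff distance less than $1$ from $A$. Metric neighborhoods of convex sets in a $\CAT(0)$ space are convex, so $\conv(A)$ lies in the $1$-neighborhood of $\conv(A')$. Since $\pi_W$ is coarsely Lipschitz, $\pi_W(\conv(A))$ lies in a uniform neighborhood of $\hull_W(A)$.

For the opposite inclusion, apply this to a pair of points $a,a'\in A$. The WP geodesic $[a,a']$ projects to a coarsely connected path in a uniform neighborhood of a geodesic from $\pi_W(a)$ to $\pi_W(a')$. It therefore comes uniformly close to every point of that geodesic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hqc}]
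Each $\hull_W(A)$ lies in the $k(0)$-neighborhood of $\pi_W(A)$. By Theorem \ref{thm:hull}(1), $\conv(A)$ lies in the $k(D+k(0))$-neighborhood of $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:path}]
Let $g$ be a WP geodesic and $s<t<s'$. Then $g(t)\in\conv\{g(s),g(s')\}$. So $\pi_W(g(t))$ is uniformly close to a geodesic from $\pi_W(g(s))$ to $\pi_W(g(s'))$. A coarsely Lipschitz path with this property in a Gromov hyperbolic space is an unparametrized quasi-geodesic, with controlled constants.
\end{proof}

\section{Short curves}\label{sec:short}

In this section we prove Theorem \ref{thm:short}. We show that the hypothesis on subsurface coefficients provides a convex function which is bounded on the part of the hull where $\alpha$ is short. Its Hessian controls the geometry on both sides of $\alpha$. The maximum principle then bounds the width of the collar of $\alpha$.

\subsection{Figure-eight curves}
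Let $P$ be a pants decomposition containing $\alpha$. On each side of $\alpha$ there is a pair of pants of $P$; the two may coincide. In it choose a figure-eight curve with one lobe around that side of $\alpha$. We call these two closed curves the \emph{figure-eights of $(P,\alpha)$}. If the lobes of a figure-eight $e$ go around boundary curves of lengths $l_1,l_2$, and the third boundary curve has length $l_3$, then by \cite[\S4.2]{buser}
\begin{equation}\label{eq:eight}
\cosh(\ell_e/2)=2\cosh(l_1/2)\cosh(l_2/2)+\cosh(l_3/2).
\end{equation}
Thus $\ell_e\geq1$, and $\ell_e$ is bounded if and only if $l_1,l_2,l_3$ are bounded.

\begin{lem}\label{lem:eight}
Let $e$ and $f$ be figure-eights of $(P,\alpha)$ and $(P',\alpha)$ on the same side of $\alpha$. In any hyperbolic metric their geodesic representatives have a common point.
\end{lem}

\begin{proof}
Fix a lift of $\alpha$ to $\mathbb H^2$, and let $J$ be the open arc at infinity on the given side of it. Since one lobe of $e$ is homotopic to $\alpha$, the geodesic $e$ has a lift on this side which crosses its own translate by $\alpha$. The translates of this lift by the powers of $\alpha$ have connected union, and they cut off compact intervals that cover $J$. The same is true for $f$.

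Suppose that $e$ and $f$ have no common point. Then an interval of the first family and an interval of the second are disjoint or nested. Some pair is nested, since both families cover $J$. Say an interval of the first family lies in an interval $I$ of the second. By connectedness all intervals of the first family lie in $I$. This is impossible because they cover $J$.
\end{proof}

\subsection{The short curve theorem}
Let $Z$ be the subsurface filled by a family of domains disjoint from $\alpha$. Then $\alpha$ is a boundary curve of $Z$ if and only if every curve crossing $\alpha$ meets a domain of the family. This condition is preserved when the family is enlarged. So in proving Theorem \ref{thm:short} we may assume that $A$ is finite, $R\geq B$ and $\eta\leq1$.

\begin{proof}[Proof of Theorem \ref{thm:short}]
Call a domain \emph{big} if it is disjoint from $\alpha$ and $\diam_W(A)>R$. Let $Z$ be the subsurface filled by the big domains, and suppose that $\alpha$ is not a boundary curve of $Z$. We will bound $\ell_\alpha$ from below on $\conv(A)$, in terms of $R$ and $\eta$.

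The curve $\alpha$ is non-peripheral in a component $U$ of $S\setminus Z$. Call a domain \emph{relevant} if it is disjoint from $\alpha$ and is not disjoint from $U$. Relevant domains are not big, and the annulus about $\alpha$ is relevant. Fix $a_0\in A$, and let $m$ be the marking given by Proposition \ref{prop:comb}(\ref{c:mark}) for $\sigma=\alpha\cup\partial U$ and $\mu=\mu(a_0)$.

\begin{claim}\label{claim:m}
For every relevant $W$ and every $a\in A$ we have $d_W(m,a)\leq C(R)$.
\end{claim}

Since $\diam_W(A)\leq R$, this is clear when $W\subseteq U$. Otherwise $\partial U$ meets $W$, and so $W$ is not disjoint from some big domain $W'$. Since $W'$ is disjoint from $U$, it does not contain $W$. Hence $\partial W'$ meets $W$. As $\diam_{W'}(A)>B$, Proposition \ref{prop:comb}(\ref{c:bgi}) places $\pi_W(\partial W')$ within $B$ of $\hull_W(A)$. The curves of $\partial W'$ do not cross $\partial U$, and $\partial U\subseteq\base(m)$. So $\pi_W(m)$ is uniformly close to $\hull_W(A)$, and the claim follows.
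\medskip

By (\ref{eq:eight}) there is a uniform $L_2$ which bounds the total length at $x$ of the two figure-eights of $(P(x),\alpha)$, whenever $\alpha\in P(x)$. In this proof truncations are taken with a uniform radius $r$ which is small for $(e,L_2)$ for every union $e$ of two closed geodesics. Let $f$ be the union of the figure-eights of $(\base(m),\alpha)$, and let
$$K=\conv(A)\cap\{\ell_\alpha\leq1\}.$$

\begin{claim}\label{claim:f}
For every $x\in K$ we have $\hl_f(x)\leq C(R)$.
\end{claim}

Let $\sigma$ be the multi-curve bounding the pairs of pants of $\base(m)$ adjacent to $\alpha$. Let $\omega\in\sigma\setminus P(x)$, and let $W$ be a domain met by $\omega$. If $\alpha$ meets $W$, then $d_W(\omega,x)$ is uniformly bounded by (\ref{eq:pin}), because $\omega$ does not cross $\alpha$. If not, $W$ is relevant. Then Claim \ref{claim:m} and Theorem \ref{thm:hull} give
\begin{equation}\label{eq:omega}
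d_W(\omega,x)\leq C(R,\eta'),
\end{equation}
provided that $W$ is non-annular or is an annulus whose core has length at least $\eta'$ at $x$.

An annulus met by a curve $\beta\in P(x)$ has core of length at least $w(L_S)$. So (\ref{eq:omega}) and Proposition \ref{prop:comb}(\ref{c:int}) bound $i(\omega,\beta)$ in terms of $R$. Now apply Lemma \ref{lem:upper} to $\sigma$ with a uniform $\epsilon$, and use (\ref{eq:omega}) with $\eta'=\epsilon$ for the twisting terms. We obtain a point within $r$ of $x$ at which all curves of $\sigma$ have length at most $C(R)$. The claim follows from (\ref{eq:eight}).
\medskip

On $\{\ell_\alpha\leq1\}$ define
$$\Psi(y)=2\log\frac1{\ell_\alpha(y)}+\ell_\alpha(y)\,d_\alpha(m,y),\qquad\Phi=\Psi+\Lambda\,\hl_f,$$
where $\Lambda$ is a uniform constant chosen below. By Claims \ref{claim:m} and \ref{claim:f} and Theorem \ref{thm:hull}(2),
\begin{equation}\label{eq:exit}
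\Phi(y)\leq C(R,\eta)\quad\text{if $y\in K$ and either $y\in A$ or $\ell_\alpha(y)=1$.}
\end{equation}
Since $A$ is finite, $\Phi$ is bounded on $K$. We may assume that $K$ is nonempty. Choose $x\in K$ with $\Phi(x)>\sup_K\Phi-1$.

Let $e$ be the union of the figure-eights of $(P(x),\alpha)$, and let
$$\Omega=\{\ell_\alpha\leq1,\ \ell_e\leq L_2+2\}.$$
Choose a curve $\gamma$ which crosses $\alpha$ exactly $k\in\{1,2\}$ times, is disjoint from the other curves of $P(x)$, and has $d_\alpha(\gamma,m)$ uniformly bounded. By (\ref{eq:eight}), the pairs of pants entered by $\gamma$ have uniformly bounded boundary lengths on $\Omega$. So (\ref{eq:length}) gives a uniform $C_3$ with
$$|\ell_\gamma/k-\Psi|\leq C_3\quad\text{on }\Omega.$$

Let $\kappa=\kappa(L_2+3)$. By Lemma \ref{lem:eight} and Lemma \ref{lem:hess}(2), applied on each side of $\alpha$, the function $\ell_f-\kappa\ell_e$ is convex on $\{\ell_e\leq L_2+3\}$. Let $u_0$ be its truncation, and set
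$$\Lambda=\frac{2C_3+3}\kappa,\qquad u=\frac{\ell_\gamma}k+\Lambda u_0.$$
By Lemma \ref{lem:trunc}, on $\Omega$ the function $u$ is convex and
$$|u-(\Phi-\Lambda\kappa\,\ell_e)|\leq C_3+\Lambda\kappa/2.$$
Let $x'\in K\cap\Omega$ be given by Lemma \ref{lem:max} with $t=1$. Then
\begin{equation}\label{eq:last}
\Phi(x')\geq\Phi(x)+\Lambda\kappa\big(\ell_e(x')-\ell_e(x)-1\big)-2C_3-1.
\end{equation}
If $\ell_e(x')=L_2+2$, then (\ref{eq:last}) gives $\Phi(x')\geq\Phi(x)+2$, contrary to the choice of $x$. So $x'\in A$ or $\ell_\alpha(x')=1$. Now (\ref{eq:exit}) and (\ref{eq:last}) bound $\Phi(x)$, and hence $\sup_K\Phi$, in terms of $R$ and $\eta$. Since $\Phi\geq2\log(1/\ell_\alpha)$ on $K$, we obtain the required lower bound for $\ell_\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:core}]
Under the first hypothesis there are no big domains for any curve $\alpha$. So Theorem \ref{thm:short} bounds all lengths from below on $\conv(A)$.

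Let $\Gamma$ be convex cocompact and let $A$ be an orbit. The orbit map of $\Gamma$ to $\mathcal C(S)$ is a quasi-isometric embedding, and the proper subsurface coefficients of pairs of points of $A$ are bounded \cite{kl,ham}. So $\conv(A)$ is thick by the first part.

Let $x\in\conv(A)$. By Theorem \ref{thm:hull}(1) and the quasiconvexity of $\pi_S(A)$, there is an $a\in A$ with $d_S(x,a)$ bounded independently of $x$. By both parts of Theorem \ref{thm:hull}, the same holds for $d_W(x,a)$ for all proper domains $W$, including annuli. The distance formula of \cite{mm2} then bounds the distance from $\mu(x)$ to $\mu(a)$ in the marking graph. Since $x$ is thick, it lies in the $\Gamma$-orbit of a fixed compact subset of $\Teich(S)$. Thus $\Gamma$ acts cocompactly on the closure of $\conv(A)$.
\end{proof}

\begin{thebibliography}{BKMM12}

\bibitem[Anc94]{ancona} A. Ancona, \emph{Convexity at infinity and Brownian motion on manifolds with unbounded negative curvature}, Rev. Mat. Iberoamericana \textbf{10} (1994).

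\bibitem[And83]{anderson} M. Anderson, \emph{The Dirichlet problem at infinity for manifolds of negative curvature}, J. Differential Geom. \textbf{18} (1983).

\bibitem[Beh06]{beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006).

\bibitem[BHS19]{bhs} J. Behrstock, M. Hagen and A. Sisto, \emph{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. \textbf{299} (2019).

\bibitem[BKMM12]{bkmm} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. \textbf{16} (2012).

\bibitem[Bow94]{bowditch} B. Bowditch, \emph{Some results on the geometry of convex hulls in manifolds of pinched negative curvature}, Comment. Math. Helv. \textbf{69} (1994).

\bibitem[Bro03]{br} J. Brock, \emph{The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. \textbf{16} (2003).

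\bibitem[BM08]{bm} J. Brock and H. Masur, \emph{Coarse and synthetic Weil-Petersson geometry: quasi-flats, geodesics and relative hyperbolicity}, Geom. Topol. \textbf{12} (2008).

\bibitem[BMM10]{bmm1} J. Brock, H. Masur and Y. Minsky, \emph{Asymptotics of Weil-Petersson geodesics I: ending laminations, recurrence, and flows}, Geom. Funct. Anal. \textbf{19} (2010).

\bibitem[BMM11]{bmm2} J. Brock, H. Masur and Y. Minsky, \emph{Asymptotics of Weil-Petersson geodesics II: bounded geometry and unbounded entropy}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[Bus92]{buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CR07]{cr} Y.-E. Choi and K. Rafi, \emph{Comparison between Teichm\"uller and Lipschitz metrics}, J. Lond. Math. Soc. \textbf{76} (2007).

\bibitem[CRS08]{crs} Y.-E. Choi, K. Rafi and C. Series, \emph{Lines of minima and Teichm\"uller geodesics}, Geom. Funct. Anal. \textbf{18} (2008).

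\bibitem[FM02]{fm} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. \textbf{6} (2002).

\bibitem[FLP79]{flp} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem[Ham05]{ham} U. Hamenst\"adt, \emph{Word hyperbolic extensions of surface groups}, arXiv:math/0505244.

\bibitem[KL08]{kl} A. Kent and C. Leininger, \emph{Shadows of mapping class groups: capturing convex cocompactness}, Geom. Funct. Anal. \textbf{18} (2008).

\bibitem[Kla99]{kla} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, preprint, 1999.

\bibitem[MM99]{mm1} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem[MM00]{mm2} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000).

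\bibitem[Min96]{minsky} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. \textbf{83} (1996).

\bibitem[MiM20]{bottle} Y. Minsky and B. Modami, \emph{Bottlenecks for Weil-Petersson geodesics}, arXiv:2001.11476.

\bibitem[Mod12]{wpbehavior} B. Modami, \emph{Prescribing the behavior of Weil-Petersson geodesics in the moduli space of Riemann surfaces}, arXiv:1212.0051.

\bibitem[Mod14]{wpasymp} B. Modami, \emph{Asymptotics of a class of Weil-Petersson geodesics and divergence of Weil-Petersson geodesics}, arXiv:1401.3234.

\bibitem[Raf14]{rafi} K. Rafi, \emph{Hyperbolicity in Teichm\"uller space}, Geom. Topol. \textbf{18} (2014).

\bibitem[RV21]{rv} K. Rafi and Y. Verberne, \emph{Geodesics in the mapping class group}, Algebr. Geom. Topol. \textbf{21} (2021).

\bibitem[Wat16]{wat} Y. Watanabe, \emph{Intersection numbers in the curve graph with a uniform constant}, Topology Appl. \textbf{204} (2016).

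\bibitem[Wlf12]{wolf} M. Wolf, \emph{The Weil-Petersson Hessian of length on Teichm\"uller space}, J. Differential Geom. \textbf{91} (2012).

\bibitem[Wol87]{woln} S. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. \textbf{25} (1987).

\bibitem[Wol03]{wols} S. Wolpert, \emph{Geometry of the Weil-Petersson completion of Teichm\"uller space}, Surveys in Differential Geometry \textbf{8} (2003).

\bibitem[Wol08]{wolb} S. Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. \textbf{79} (2008).

\end{thebibliography}

\end{document}
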